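\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\lit}{\mathsf{lit}}
\newcommand{\fp}{\mathsf{fp}}
\newcommand{\low}{\mathsf{low}}
\newcommand{\eps}{\varepsilon}

\title{Near-Optimal Parameterized Inapproximability of\\ Densest $k$-Subgraph and 2-CSP without ETH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Densest $k$-Subgraph} we are given a graph and must choose $k$ vertices that span as many edges as possible. A ratio of $O(k)$ is trivial to achieve. For fixed parameter tractable (FPT) algorithms, the best lower bound from a worst-case assumption has been $k^{o(1)}$, due to Chalermsook et al.\ [FOCS 2017] under Gap-ETH. Polynomial lower bounds were known only from an average-case hypothesis about planted cliques. Moreover, recent preprints refute the Exponential Time Hypothesis (ETH), and with it Gap-ETH.

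In this paper we prove that, for every $\eps>0$, \textsc{Densest $k$-Subgraph} has no FPT approximation with ratio $k^{1-\eps}$. Our assumption is worst-case, involves no gap, and is weaker than ETH: for some constant $d$, solving systems of degree-$d$ equations over $\F_2$ takes exponential time. We show that it is hard to tell graphs with a $k$-clique from graphs in which all small subgraphs are $k^{\eps}$-degenerate. This also gives near-optimal lower bounds for \textsc{2-CSP} and \textsc{Smallest $k$-Edge Subgraph}.

We then determine the exact FPT-approximability of satisfiable \textsc{$\Delta$-Regular 2-CSP} under the same assumption: for every $\Delta\ge3$ the threshold is $2/\Delta$. The case $\Delta=3$ is the source problem for the ETH-based lower bounds of Lokshtanov, Sahu, Saurabh, Surianarayanan and Xue [SODA 2025] on \textsc{Capacitated $d$-Hitting Set}, so those bounds hold without ETH.
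\end{abstract}

\section{Introduction}

In the \textsc{2-CSP} problem the input is a graph on $k$ variables, a domain for each variable, and a binary relation for each edge. The \emph{value} of an instance is the largest fraction of the relations that one assignment satisfies. In \textsc{$\Delta$-Regular 2-CSP} the graph is $\Delta$-regular. In \textsc{Densest $k$-Subgraph} the input is a graph and an integer $k$, and the task is to find $k$ vertices spanning the largest number of edges. An algorithm is FPT if it runs in time $f(k)n^{O(1)}$. Throughout, algorithms may be randomized with bounded error.

These two problems are the starting point of many lower bounds in parameterized approximation. For example, Lokshtanov, Sahu, Saurabh, Surianarayanan and Xue~\cite{LSSSX25} gave FPT-approximation algorithms for \textsc{Capacitated $d$-Hitting Set}, and derived all their inapproximability results from \textsc{3-Regular 2-CSP}. They concluded by asking for the optimal ratio for their problem, and connected that question to a better understanding of basic problems such as \textsc{3-Regular 2-CSP}. We take up the basic problems. We first recall what is known about them.

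\smallskip\noindent{\bf Densest $k$-Subgraph:} Any $\lfloor k/2\rfloor$ edges form an $O(k)$-approximation. Under Gap-ETH, Chalermsook et al.~\cite{CCK17} ruled out FPT algorithms with ratio $k^{o(1)}$, and pointed out that their proof does not reach the trivial ratio. Manurangsi, Rubinstein and Schramm~\cite{MRS21} explained why that method gives no polynomial ratio. They obtained the optimal bound $o(k)$ from the Strongish Planted Clique Hypothesis, which is an average-case assumption. To our knowledge, no polynomial FPT lower bound has been derived from any worst-case assumption.

\smallskip\noindent{\bf Dense and Sparse 2-CSP:} Dinur and Manurangsi~\cite{DM18} ruled out a ratio of $k^{1-o(1)}$ under Gap-ETH. The statement that some constant gap is hard for FPT algorithms is the Parameterized Inapproximability Hypothesis (PIH)~\cite{LRSZ20}. Guruswami et al.~\cite{GLRSW24} derived it from ETH. For $3$-regular instances this gives a small unspecified gap.

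\smallskip\noindent{\bf The status of ETH:} Three recent preprints~\cite{Ope26,Cla26,MP26} announce that ETH is false. Gap-ETH is then false too, and the worst-case lower bounds above, including those of~\cite{LSSSX25}, are left without a foundation.

\smallskip
We work with the following assumption.

\begin{hypothesis}[Polynomial Equations Hypothesis, PEH]\label{hyp}
There are an integer $d\ge2$ and a real $\delta_0>0$ with the following property. No algorithm decides, in time $2^{\delta_0N}$ times a polynomial in the input size, whether a system of polynomial equations of degree at most $d$ in $N$ variables over $\F_2$ has a solution.
\end{hypothesis}

A clause on three literals is a cubic equation, so (randomized) ETH implies PEH. However, a single equation may have $\Theta(N^d)$ monomials, and we know of no reduction from such systems to \textsc{3-SAT} with $O(N)$ variables. As far as we know, the new \textsc{3-SAT} algorithms therefore leave PEH standing. The algorithms of Lokshtanov et al.~\cite{LPTWY17} and Dinur~\cite{Din21} beat exhaustive search but take exponential time even for $d=2$.

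Our main result concerns graphs whose vertices are colored with $k$ colors. A \emph{colorful clique} is a clique with one vertex of each color. We call a graph \emph{$(D,L)$-sparse} if all of its subgraphs on at most $L$ vertices are $D$-degenerate.

\begin{theorem}\label{thm:main}
Assume PEH. For every $\eps>0$ and $c\ge1$ there are arbitrarily large integers $k$ such that the following holds for every $L$. No algorithm with running time $O(n^c)$ distinguishes $n$-vertex graphs, colored with $k$ colors, that have a colorful clique from those that are $(k^\eps,L)$-sparse.
\end{theorem}

The integer $k$ in Theorem~\ref{thm:main} is a constant. Hence the theorem excludes running time $f(k)n^{O(1)}$ for every function $f$, computable or not. In \textsc{Smallest $k$-Edge Subgraph} the task is to find as few vertices as possible that span $k$ edges. Choosing $k$ arbitrary edges gives ratio $O(\sqrt k)$.

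\begin{corollary}\label{cor:apps}
Assume PEH and let $\eps>0$. No FPT algorithm approximates
\begin{enumerate}
\item \textsc{Densest $k$-Subgraph} within $k^{1-\eps}$, even on graphs that contain a $k$-clique;
\item \textsc{2-CSP} with $k$ variables within $k^{1-\eps}$, even on satisfiable instances;
\item \textsc{Smallest $k$-Edge Subgraph} within $k^{1/2-\eps}$.
\end{enumerate}
\end{corollary}

All three exponents are optimal. For constraint graphs of bounded degree we obtain the exact threshold.

\begin{theorem}\label{thm:regular}
Let $\Delta\ge3$. Given a satisfiable instance of \textsc{$\Delta$-Regular 2-CSP}, an assignment satisfying a $2/\Delta$ fraction of the constraints can be found in polynomial time. Assuming PEH, for every $\eps>0$, no FPT algorithm distinguishes satisfiable instances from instances of value at most $2/\Delta+\eps$.
\end{theorem}

Thus the threshold for satisfiable \textsc{3-Regular 2-CSP} is $2/3$. Finally we return to the problems of~\cite{LSSSX25}. In \textsc{Multi-Dimensional Knapsack} we must choose as few as possible of the given nonnegative integer vectors so that their sum dominates a target vector. The parameters are the solution size $k$ and the dimension.

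\begin{corollary}\label{cor:cap}
Assume PEH. There are constants $c>1$ and $a$ such that no FPT algorithm
\begin{enumerate}
\item approximates \textsc{Capacitated Vertex Cover} in multigraphs within a factor $c$, or
\item distinguishes instances of \textsc{Multi-Dimensional Knapsack} with a solution of size $k$ from those with no solution of size at most $2k-(\log k)^a$.
\end{enumerate}
The second gap also holds for the weight in \textsc{Weighted Capacitated Vertex Cover} in multigraphs.
\end{corollary}

We do not determine the optimal ratio for \textsc{Capacitated $d$-Hitting Set}; that question of~\cite{LSSSX25} remains open.

\medskip\noindent{\bf Related Work.}
The survey of Feldmann et al.~\cite{FKLM20} covers parameterized approximation in general. In the polynomial-time setting, Lee and Manurangsi~\cite{LM24} and Minzer and Zheng~\cite{MZ24} proved hardness of approximating \textsc{2-CSP} of degree $\Delta$ within $\Delta/2-o(\Delta)$ for large $\Delta$. These results have imperfect completeness. They use constant domains, where the problem is trivially FPT in the number of variables. The spanning tree algorithm behind the easy half of Theorem~\ref{thm:regular} appears in~\cite{LM24}.

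Our proofs use several known ideas. Lemma~\ref{lem:base} combines low-degree arithmetization~\cite{BFLS91}, the row and column consistency test of verifiable secret sharing~\cite{BGW88}, and the consistency graph of~\cite{FGLSS96}. Applying one code in parallel to many coordinates is also central to~\cite{GLRSW24}. Lemma~\ref{lem:dual} is a weighted form of the counting inequality in Manurangsi's proof for \textsc{Densest $k$-Subgraph}~\cite{Man17}, whose graph was subsampled in~\cite{CCK17}. Our random edge deletions play the role of Lin's threshold graphs~\cite{Lin18}. Graph products in hardness of approximation go back to~\cite{BS92}, and a union bound on the density of small subgraphs of a product is used in~\cite{MRS21}. Section~\ref{sec:regular} uses min-hashing~\cite{Bro97}. The main new ingredients are the amplification step of Lemma~\ref{lem:step}, its iteration, and the constraint graph of Lemma~\ref{lem:graph}.

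\medskip\noindent{\bf Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} outlines the main proof. Theorem~\ref{thm:main} and Corollary~\ref{cor:apps} are proved in Section~\ref{sec:main}, Theorem~\ref{thm:regular} in Section~\ref{sec:regular}, and Corollary~\ref{cor:cap} in Section~\ref{sec:cap}. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and logarithms are in base $2$. A graph is \emph{$D$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $D$. The vertices of such a graph can be ordered so that each has at most $D$ later neighbors. In particular, the number of edges is at most $D$ times the number of vertices. We say that a tuple of vertices \emph{forms a clique} if any two of its entries are equal or adjacent.

\begin{definition}
A \emph{$(K,m)$-labelled graph} is a graph with at most $2^m$ vertices, together with a set of $K^2$ \emph{slots}. Each vertex has a color in $[K]$ and a partial map from the slots to $\{0,1\}^m$. Two vertices are \emph{consistent} if their maps agree wherever both are defined. We require adjacent vertices to be consistent. A set of vertices is consistent if its members are pairwise consistent. The graph is \emph{$B$-bounded} if every consistent set has at most $B$ vertices.
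\end{definition}

In our reductions $m$ is linear in $N$, and all of $K,L,s,t$ are constants. We write \emph{whp} for ``with probability tending to $1$ as $m\to\infty$''. We ignore the rounding of probabilities, since they can be approximated with exponentially small error.

Fix a set of $M$ \emph{positions} and a real $0<\delta<1$. A \emph{literal} is a pair consisting of a position and a bit. The two literals at one position are \emph{opposite}. A \emph{random sample} is a set of literals chosen independently at each position: no literal with probability $\frac{1-\delta}{1+\delta}$, and each single literal with probability $\frac{\delta}{1+\delta}$.

Let $\Lambda$ be a set of literals. Let $a(\Lambda)$ count the positions where $\Lambda$ has no literal, and $b(\Lambda)$ those where it has both. Define
\[
\wt(\Lambda)=(1-\delta)^{a(\Lambda)}(1+\delta)^{b(\Lambda)}.
\]
Let $\Lambda^*$ be the set of literals whose opposite is not in $\Lambda$.

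\begin{lemma}\label{lem:dual}
A random sample is contained in $\Lambda$ with probability $\wt(\Lambda)(1+\delta)^{-M}$. The function $\wt$ is monotone under inclusion, and $\wt(\Lambda)\,\wt(\Lambda^*)\le(1-\delta^2)^{b(\Lambda)}$.
\end{lemma}

\begin{proof}
A position where $\Lambda$ has $0$, $1$ or $2$ literals contributes a factor $\frac{1-\delta}{1+\delta}$, $\frac1{1+\delta}$ or $1$ to the probability, respectively. This gives the first two statements. Since $a(\Lambda^*)=b(\Lambda)$ and $b(\Lambda^*)=a(\Lambda)$, the product equals $(1-\delta^2)^{a(\Lambda)+b(\Lambda)}$.
\end{proof}

\section{Technical Overview of the $k^{1-\eps}$ Lower Bound}\label{sec:overview}

We first turn a system of equations into a labelled graph with $K$ colors and $2^{O(N/\log K)}$ vertices. A solution gives a colorful clique. If there is no solution, every consistent set has only $(\log K)^{O(1)}$ vertices. This is a large gap for \textsc{Clique}, but it says nothing about density. A dense subgraph need not be consistent, and may consist of many conflicting vertices from just two colors.

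Random edge deletion gives some control. Keep each edge with probability $n^{-\theta}$. Then small subgraphs become $O(1/\theta)$-degenerate. For a $k$-clique to survive among polynomially many copies of its vertices we need $\theta=O(1/k)$, so we obtain degeneracy about $k$ and no gap.

To create a gap we multiply two structures in such a way that a dense subgraph can exploit only one of them. Suppose that $G$ has $K$ colors, and that its small subgraphs are $D$-degenerate in the negative case. We add random \emph{nodes}, each of which guesses a random set of bits of an encoding of the slots. A new vertex is a pair consisting of a node and a $t$-tuple of vertices of $G$. In the positive case there are $K^s$ correct nodes and $K^t$ correct tuples, and they give a clique of size $K^{s+t}$. In the negative case a dense subgraph has two options.
\begin{itemize}
\item It uses few nodes. Then its density comes from the tuples, and is at most about $D^t$.
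\item It uses many nodes. By edge deletion these contribute at most about $K^s$. They also read nearly all bits of all slots, which forces the vertices of $G$ around them to be consistent. So the tuples contribute almost nothing.
\end{itemize}
Thus the clique sizes multiply, while the degeneracy is only the larger of $D^t$ and $K^s$. We choose $s$ to make these two equal. Then $\log K/\log D$ increases by almost $1$, and $O(1/\eps)$ rounds give the theorem.

Two points make the iteration possible. First, each round loses a factor $K^{O(1)}$, where the exponent is an absolute constant. Taking $t$ large makes this loss negligible. Second, the next round again needs consistent sets to be small. For this we attach to each node an $s$-tuple of vertices of $G$, called its tag, and we write the name of the node into a new slot indexed by the colors of the tag.

\section{Parameterized Inapproximability of \textsc{Densest $k$-Subgraph}}\label{sec:main}

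The reduction consists of the following two lemmas.

\begin{lemma}\label{lem:base}
Fix $d\ge2$ and a sufficiently large integer $b$. Put $K=2^b$ and $h=(d+1)b^{2d+2}$. There is a randomized algorithm that takes a system of equations of degree at most $d$ in $N$ variables over $\F_2$, with $N$ sufficiently large, and outputs a $(K,m)$-labelled graph $G$ with $m=\lceil5(d+3)N/b\rceil$. It runs in time $2^{O(m)}$ times a polynomial in the input size. If the system has a solution, then $G$ has a colorful clique. Otherwise $G$ is whp $h$-bounded.
\end{lemma}

\begin{lemma}\label{lem:step}
Fix integers $s\ge2$ and $t\ge0$, and let $K$ be sufficiently large in terms of $s$ and $t$. There is a randomized algorithm that takes a $(K,m)$-labelled graph $G$ and outputs a $(K^{s+t},(s+t+14)m)$-labelled graph $G'$. It runs in time $O(2^{Cm})$, where $C$ depends only on $s$ and $t$. For all $B,D\ge1$ and every fixed $L$ the following hold.
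\begin{enumerate}
\item If $G$ has a colorful clique, then whp so does $G'$.
\item If $G$ is $B$-bounded, then $G'$ is $B^{s+t}$-bounded.
\item Suppose that $G$ is $B$-bounded, and that either $t=0$ or $G$ is $(D,(s+t+1)L)$-sparse. Then whp $G'$ is $(D',L)$-sparse, where
\[
D'=K^{36}\,(D^t+K^sB^t).
\]
\end{enumerate}
\end{lemma}

We derive the main results from these lemmas before proving them.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $d$ and $\delta_0$ be as in PEH, and let $J=\lceil2/\eps\rceil$. Choose a large integer $b$. Given a system of equations, let $G_0$ be the graph from Lemma~\ref{lem:base}. Obtain $G_1$ from $G_0$ by Lemma~\ref{lem:step} with $s=37$ and $t=0$. For $1\le j<J$, obtain $G_{j+1}$ from $G_j$ by Lemma~\ref{lem:step} with
\[
s=2\tau_j,\qquad t=j\tau_j,\qquad\text{where }\tau_j=19(j+1).
\]
Let $K_j$ be the number of colors of $G_j$. The values of $s$ and $t$ do not depend on $b$, so all applications of the lemma are valid once $b$ is large.

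If the system has a solution, then whp $G_J$ has a colorful clique. Suppose it has none. Then whp each $G_j$ is $B_j$-bounded, where $B_j$ is polynomial in $b$. We show by induction on $j\ge1$ that, for every fixed $L$, whp $G_j$ is $(K_j^{2/j},L)$-sparse.

For $j=1$ we have $D'=K_0^{36}(1+K_0^{37})\le K_0^{74}=K_1^2$. For the induction step write $K=K_j$ and $\tau=\tau_j$, and take $D=K^{2/j}$. Then $D^t=K^s=K^{2\tau}$. Since $K\ge2^b$, we have $2B_j^t\le K$ for large $b$. Hence $D'\le K^{2\tau+37}$. On the other hand $K_{j+1}=K^{(j+2)\tau}$, so
\[
K_{j+1}^{2/(j+1)}=K^{2\tau+2\tau/(j+1)}=K^{2\tau+38}\ge D'.
\]
This completes the induction.

Put $k=K_J$. In the negative case $G_J$ is whp $(k^\eps,L)$-sparse. The size of $G_J$ is at most $2^{C'N/b}$, and so is the time to construct it, up to a polynomial factor. Here $C'$ depends only on $d$ and $\eps$. An algorithm as in the theorem would therefore solve the system in time $2^{cC'N/b}$ times a polynomial. For every sufficiently large $b$ this contradicts PEH.
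\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:apps}}]
We may assume $\eps<1/2$. Apply Theorem~\ref{thm:main} with $\eps/2$ in place of $\eps$, with $L=k^2$, and with $c$ large enough to cover the running time of the supposed algorithm. Some $k$ vertices span $\binom k2$ edges in the positive case. Any $k$ vertices span at most $k^{1+\eps/2}$ edges in the negative case. For large $k$ the ratio exceeds $k^{1-\eps}$, which proves the first item.

For the second item, take one variable for each color, with the color class as its domain. The relation between any two variables is adjacency.

For the third item, ask for $\ell=\binom k2$ edges. In the positive case $k$ vertices suffice. In the negative case any $\ell$ edges have at most $L$ endpoints, and hence at least $\ell/k^{\eps/2}$ endpoints. For large $k$ the ratio exceeds $\ell^{1/2-\eps}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:base}}

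Replace the system by $2N$ independent uniformly random $\F_2$-linear combinations of its equations. Solutions are preserved. A non-solution survives with probability $2^{-2N}$, so whp an unsolvable system stays unsolvable. Add the equations $x_i^2=x_i$. The resulting $3N$ equations have the same solutions over the field $\F$ of order $K$ as over $\F_2$.

Let $R=b^2$, and let $n_0$ be the smallest multiple of $h$ that is at least $3N/R$. Pad with unused variables and trivial equations, so that there are $R$ blocks $x_1,\dots,x_R\in\F^{n_0}$ of variables and $R$ blocks of $n_0$ equations. A monomial involves at most $d$ blocks of variables. So the $j$-th block of equations can be written as
\begin{equation}\label{eq:block}
\sum_{i\in[R]^d}g_{j,i}(x_{i_1},\dots,x_{i_d})=0,
\end{equation}
where each $g_{j,i}:(\F^{n_0})^d\to\F^{n_0}$ is a polynomial map of degree at most $d$.

Let $I=[R]\times[R]^d$. Then $h=(d+1)|I|$, and $h\le K$ as $b$ is large. Identify $I$ with a subset of $\F$. Let $\lambda_{j,i}(z)$ be the Lagrange polynomials of $I$; they have degree less than $|I|$. Put
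\[
g(z,y_1,\dots,y_d)=\sum_{(j,i)\in I}\lambda_{j,i}(z)\,g_{j,i}(y_1,\dots,y_d).
\]

\smallskip\noindent{\bf Proofs and tests.}
Let $\cC$ be the $\F$-vector space of all tuples $(X_1,\dots,X_d,P)$ of univariate polynomials that satisfy two conditions.
\begin{itemize}
\item There is $\xi\in\F^R$ such that $X_l=\sum_{(j,i)\in I}\xi_{i_l}\lambda_{j,i}$ for all $l\in[d]$.
\item We have $\deg P<h$, and $\sum_{i\in[R]^d}P((j,i))=0$ for all $j\in[R]$.
\end{itemize}
Then $\dim\cC\le R+h\le2h$. A \emph{proof} is an element $w\in\cC^{n_0}$. We view it as a tuple $(X_1,\dots,X_d,P)$ of polynomials with values in $\F^{n_0}$, and write $w(p)\in(\F^{d+1})^{n_0}$ for its value at $p\in\F$. A value $y=(y_1,\dots,y_d,y_0)$, with each $y_l\in\F^{n_0}$, \emph{passes at $p$} if $y_0=g(p,y_1,\dots,y_d)$.

\begin{claim}\label{clm:proof}
If the system has a solution, then there is a proof $w$ such that $w(p)$ passes at $p$ for all $p\in\F$. Conversely, if for some proof $w$ the value $w(p)$ passes at $p$ for $h$ points $p$, then the system has a solution.
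\end{claim}

\begin{proof}
Given a solution, put $X_l=\sum_{(j,i)}x_{i_l}\lambda_{j,i}$ and $P(z)=g(z,X_1(z),\dots,X_d(z))$. Then $\deg P<h$ and $P((j,i))=g_{j,i}(x_{i_1},\dots,x_{i_d})$. By~\eqref{eq:block} this is a proof, and it passes everywhere.

Conversely, the vectors $\xi$ of the $n_0$ coordinates of $w$ define blocks $x_1,\dots,x_R$. The polynomials $P(z)$ and $g(z,X_1(z),\dots,X_d(z))$ have degree less than $h$ and agree at $h$ points, so they are equal. Evaluating them at $(j,i)$ and summing over $i$ gives~\eqref{eq:block}.
\end{proof}

Let $V$ be an $\F$-vector space. Split $y\in V^{n_0}$ into $h$ consecutive parts $y^{(0)},\dots,y^{(h-1)}$ of equal length, and define the \emph{fingerprint}
\[
\fp_p(y)=\sum_{l=0}^{h-1}p^l\,y^{(l)}\in V^{n_0/h}.
\]
For any $h$ distinct points $p_1,\dots,p_h$, the map $y\mapsto(\fp_{p_l}(y))_{l\in[h]}$ is a bijection, because a Vandermonde matrix is invertible. For a proof $w$ we have $\fp_p(w)(p')=\fp_p(w(p'))$.

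\smallskip\noindent{\bf Construction:}
The colors are the elements of $\F$, and the slots are the elements of $\F\times\F$. The vertices of color $p$ are the pairs $(y,u)\in(\F^{d+1})^{n_0}\times\cC^{n_0/h}$ such that $y$ passes at $p$ and $\fp_p(y)=u(p)$. For every $p'\in\F$, this vertex maps the slot $(p,p')$ to $\fp_{p'}(y)$ and the slot $(p',p)$ to $u(p')$. Two distinct vertices are adjacent if they are consistent.

There are at most $K^{1+(d+3)n_0}$ vertices. For large $N$ we have $n_0\le4N/b^2$, so this is at most $2^m$. A slot value fits in $m$ bits, and the graph can be built in the stated time.

\smallskip\noindent{\bf Completeness.}
Let $w$ be a proof that passes everywhere. The vertices $(w(p),\fp_p(w))$, for $p\in\F$, form a colorful clique.

\smallskip\noindent{\bf Soundness.}
Since $K\ge h$, the slot values of a vertex determine both $y$ and $u$. So distinct vertices of one color are inconsistent. Suppose that there are $h$ pairwise consistent vertices $(y_l,u_l)$, and let $p_1,\dots,p_h$ be their distinct colors. Let $w$ be the proof with $\fp_{p_l}(w)=u_l$ for all $l\in[h]$. For all $l,l'\in[h]$, agreement on the slot $(p_{l'},p_l)$ gives
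\[
\fp_{p_l}(y_{l'})=u_l(p_{l'})=\fp_{p_l}(w(p_{l'})).
\]
Hence $y_{l'}=w(p_{l'})$ for every $l'$. By Claim~\ref{clm:proof} the system has a solution. \qed

\subsection{Proof of Lemma~\ref{lem:step}}

Fix an encoding $\{0,1\}^m\to\{0,1\}^{8m}$ with minimum distance at least $2m$. The greedy Gilbert--Varshamov construction finds one in time $2^{O(m)}$. A position is a pair consisting of a slot and an index in $[8m]$. For $v\in V(G)$, let $\lit(v)$ be the set of literals that spell out the encodings of the values that $v$ gives to its slots. We set
\[
M=8K^2m,\qquad\delta=K^{-2},\qquad\gamma=m/K^4,\qquad Z=K^7,\qquad T=\big\lceil(1+\delta)^M2^{\gamma/2}\big\rceil.
\]
Note that $T\le2^{13m}$. A set $\Lambda$ of literals is \emph{light} if $\wt(\Lambda)\le2^{-\gamma}$.

\begin{claim}\label{clm:light}
Let $u,v\in V(G)$ be inconsistent, and let $\Lambda\supseteq\lit(u)\cup\lit(v)$. Then $\Lambda$ or $\Lambda^*$ is light.
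\end{claim}

\begin{proof}
The distance of the encoding gives $b(\Lambda)\ge2m$. By Lemma~\ref{lem:dual} we have $\wt(\Lambda)\wt(\Lambda^*)\le(1-\delta^2)^{2m}\le2^{-2\gamma}$.
\end{proof}

\noindent{\bf Construction:}
For every tuple in $V(G)^s$ create $T$ \emph{nodes}, and call the tuple their \emph{tag}. Give each node $\alpha$ an independent random sample $\lit(\alpha)$. The nodes and the vertices of $G$ are together called \emph{atoms}. There are at most $2^{(s+14)m}$ atoms. We toss independent coins as follows.
\begin{itemize}
\item Each pair of a node and a vertex of $G$ gets a coin that shows heads with probability $2^{-\gamma/(8K)}$.
\item Each pair of nodes gets a coin that shows heads with probability $2^{-\gamma/(8K^s)}$.
\end{itemize}
Let $H$ be the following graph on the atoms. It contains the edges of $G$. A pair $a,a'$ that includes a node is an edge if its coin shows heads and no literal of $\lit(a)$ is opposite to a literal of $\lit(a')$.

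Consider a pair $(\alpha,S)$, where $\alpha$ is a node and $S\in V(G)^t$. Its atoms are $\alpha$, the entries of the tag of $\alpha$, and the entries of $S$. The vertices of $G'$ are the pairs whose atoms form a clique in $H$. The color of $(\alpha,S)$ is the list of the colors of the tag and of $S$, which is an element of $[K]^{s+t}$.

We keep the old slots and add one new slot for each element of $[K]^s$. The map of $(\alpha,S)$ is the union of the maps of the vertices of $G$ among its atoms. These are pairwise consistent, as they form a clique in $G$. In addition, $(\alpha,S)$ writes the name of $\alpha$ into the new slot indexed by the colors of the tag. Two distinct vertices of $G'$ are adjacent if they are consistent and all their atoms together form a clique in $H$.

After padding the set of slots and the slot values, $G'$ is a $(K^{s+t},(s+t+14)m)$-labelled graph. It can be built in the stated time.

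\smallskip\noindent{\bf Completeness.}
Let $Q$ be a colorful clique of $G$. Extend the maps of its vertices to one map on all slots, and let $\Lambda$ be the set of literals of its encoding. Then $\Lambda$ has one literal at each position, so $\wt(\Lambda)=1$.

Process the $K^s$ tags in $Q^s$ one at a time. For each we look for a node with this tag whose sample lies in $\Lambda$, and whose coins with all vertices of $Q$ and with all previously chosen nodes show heads. Each of the $T$ candidates qualifies independently with probability at least $(1+\delta)^{-M}2^{-\gamma/4}$. So the search fails with probability at most $\exp(-2^{\gamma/4})$, and whp all $K^s$ searches succeed.

The chosen nodes and $Q$ form a clique in $H$, and different chosen nodes use different new slots. The pairs $(\alpha,S)$ with $\alpha$ a chosen node and $S\in Q^t$ therefore form a colorful clique of $G'$. This proves the first item.

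\smallskip\noindent{\bf Consistent sets.}
Take a consistent set in $G'$. The vertices of $G$ among its atoms are pairwise consistent, so there are at most $B$ of them. Hence at most $B^s$ tags and at most $B^t$ tuples $S$ occur. Two distinct nodes with the same tag write different names into the same slot, so at most $B^s$ nodes occur. This proves the second item.

\smallskip\noindent{\bf Soundness.}
Put $L_0=(s+t+1)L$. We need two properties of the random choices.

\begin{claim}\label{clm:coins}
Whp every set of $x\le L_0$ atoms spans at most $Zx$ edges of $H$ between a node and a vertex of $G$, and at most $ZK^sx$ edges of $H$ between two nodes.
\end{claim}

\begin{proof}
Fix a set of $x\ge1$ atoms. It has at most $x^2$ coins. The first bound fails with probability at most $2^{x^2}2^{-\gamma Zx/(8K)}=O(2^{-K^2mx/8})$. The second fails with probability at most $2^{x^2}2^{-\gamma Zx/8}=O(2^{-K^3mx/8})$. There are at most $2^{(s+14)mx}$ sets of $x$ atoms and $K$ is large, so a union bound applies.
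\end{proof}

Let $U\subseteq V(G)$ be nonempty, let $Y$ be a set of nodes, and let $\Lambda_0$ be a set of literals. Consider $\Lambda_0$ together with all sets $\Lambda^*$, where $\Lambda=\bigcup_{a\in X}\lit(a)$ for some $X\subseteq U\cup Y$. Let $\cL(U,Y,\Lambda_0)$ be the family of those among them that are light.

\begin{claim}\label{clm:samples}
Whp the following holds for all $U$, $Y$ and $\Lambda_0$ as above with $|U|+|Y|\le L_0$. At most $Z(|U|+|Y|)$ nodes outside $Y$ have their tag in $U^s$ and their sample contained in a member of $\cL(U,Y,\Lambda_0)$.
\end{claim}

\begin{proof}
Fix $U$, $Y$ and $\Lambda_0$, and put $x=|U|+|Y|$. Condition on the samples of the nodes in $Y$. This fixes the family, which has at most $2^x+1=O(1)$ members. At most $|U|^sT$ nodes outside $Y$ have their tag in $U^s$. By Lemma~\ref{lem:dual}, each of them is counted with probability $O(2^{-\gamma}(1+\delta)^{-M})$, independently of the others. So the expected count is $\mu=O(2^{-\gamma/2})$. The count reaches $Zx$ with probability at most $\mu^{Zx}=O(2^{-K^3mx/2})$.

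For given $x$, the number of choices of $U$, $Y$ and $\Lambda_0$ is at most $2^{(s+14)mx}4^M=2^{(s+14)mx+16K^2m}$. As $K$ is large, a union bound applies.
\end{proof}

Assume from now on that the conclusions of both claims hold. Let $F$ be a nonempty subgraph of $G'$ with at most $L$ vertices. We must find a vertex of degree at most $D'$ in $F$.

Let $\cA$ be the set of nodes, and $\cU$ the set of vertices of $G$, that occur as atoms in $F$. Both are nonempty, and $|\cA|+|\cU|\le L_0$. For $a\in\cA\cup\cU$, let $\nu(a)$ be the number of vertices of $F$ all of whose atoms lie in the closed neighborhood of $a$ in $H$. Some vertex of $F$ has $a$ as an atom, and all neighbors of that vertex in $F$ are counted by $\nu(a)$. So it suffices to find an atom $a$ with $\nu(a)\le D'$.

\smallskip\noindent{\bf Case 1 ($|\cU|\ge|\cA|/Z^2$):}
By Claim~\ref{clm:coins} there are at most $2Z^3|\cU|$ edges between $\cA$ and $\cU$. So more than half of the vertices in $\cU$ have at most $4Z^3$ neighbors in $\cA$. If $t\ge1$, then $G[\cU]$ is $D$-degenerate, so more than half of them have at most $4D$ neighbors in $\cU$. A vertex of $F$ is determined by its node and its $t$-tuple. Hence some $u\in\cU$ satisfies
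\[
\nu(u)\le4Z^3(4D+1)^t\le D'.
\]

\smallskip\noindent{\bf Case 2 ($|\cU|<|\cA|/Z^2$):}
Call $\alpha\in\cA$ \emph{typical} if it has at most $8Z$ neighbors in $\cU$ and at most $8ZK^s$ neighbors in $\cA$. By Claim~\ref{clm:coins}, each condition fails for less than a quarter of $\cA$. So more than half of the nodes in $\cA$ are typical.

For a typical node $\alpha$, let $U_\alpha$ be its set of neighbors in $\cU$. Let $Y_\alpha$ be the set of its neighbors in $\cA$ whose tag lies in $U_\alpha^s$. Every vertex counted by $\nu(\alpha)$ has its node in $Y_\alpha\cup\{\alpha\}$, and its tuple is an element of $U_\alpha^t$ that forms a clique. We are done in each of the following two situations.
\begin{itemize}
\item Some typical $\alpha$ has $U_\alpha$ consistent. Then $|U_\alpha|\le B$, so $\nu(\alpha)\le(8ZK^s+1)B^t\le D'$.
\item Some typical $\alpha$ has $|Y_\alpha|<32Z^4$. If $t=0$, then $\nu(\alpha)\le32Z^4\le D'$. If $t\ge1$, order $U_\alpha$ so that each vertex has at most $D$ later neighbors. A tuple that forms a clique is specified by the index of an earliest entry, that entry, and one of at most $D+1$ options for each other entry. Hence
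\[
\nu(\alpha)\le32Z^4\cdot8Zt(D+1)^{t-1}\le K^{36}D^t\le D'.
\]
Here we used $Z^5=K^{35}$ and that $K$ is large in terms of $t$.
\end{itemize}

Suppose that neither situation occurs. Then for every typical $\alpha$, the set $U_\alpha$ contains two inconsistent vertices and $|Y_\alpha|\ge32Z^4$. We derive a contradiction.

Let $Y$ contain each node of $\cA$ independently with probability $Z^{-2}$. Call a typical node $\alpha$ \emph{caught} if $\alpha\notin Y$ and $|Y\cap Y_\alpha|>8Z^2$. The binomial variable $|Y\cap Y_\alpha|$ has mean at least $32Z^2$. By Chebyshev's inequality, $\alpha$ is caught with probability at least $2/3$. So the expected number of caught nodes exceeds $|\cA|/3$.

Let $\alpha$ be caught, and let $u,v\in U_\alpha$ be inconsistent. Put
\[
\Lambda=\lit(u)\cup\lit(v)\cup\bigcup_{\beta\in Y\cap Y_\alpha}\lit(\beta).
\]
The set $\Lambda$ contains the samples of more than $8Z^2\ge Z|U_\alpha|$ nodes with tags in $U_\alpha^s$. By Claim~\ref{clm:samples}, applied to the triple $(U_\alpha,\emptyset,\Lambda)$, it is not light. So $\Lambda^*$ is light by Claim~\ref{clm:light}, and therefore $\Lambda^*\in\cL(\cU,Y,\emptyset)$. Moreover, $\alpha$ is adjacent in $H$ to every atom used to form $\Lambda$, so $\lit(\alpha)\subseteq\Lambda^*$.

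The tag of $\alpha$ lies in $\cU^s$. Thus Claim~\ref{clm:samples}, applied to the triple $(\cU,Y,\emptyset)$, shows that at most $Z(|\cU|+|Y|)$ nodes are caught, whatever $Y$ is. The expectation of this bound is at most $2|\cA|/Z<|\cA|/3$. This contradiction proves the third item. \qed

\section{Parameterized Inapproximability of \textsc{$\Delta$-Regular 2-CSP}}\label{sec:regular}

We place tuples of colors on the vertices of a $\Delta$-regular graph. The tuples change little along an edge, but no cycle keeps half of its coordinates inside a small set of colors. We use the theorem of Erd\H{o}s and Sachs~\cite{ES63} in the following form: for every $\Delta\ge3$ and all large $g$, there is a $\Delta$-regular graph of girth at least $g$ with at most $\Delta^g$ vertices.

\begin{lemma}\label{lem:graph}
For every $\Delta\ge3$ and $0<\eta<1$ there is an even integer $t$ such that the following holds for all large $k$. There are a $\Delta$-regular graph $H$ and a map $\varphi:V(H)\to[k]^t$ with two properties.
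\begin{enumerate}
\item On average over the edges $xy$ of $H$, the tuples $\varphi(x)$ and $\varphi(y)$ differ in at most $2\eta t$ coordinates.
\item For $Y\subseteq[k]$, let $V_Y$ be the set of vertices $x$ such that at least $t/2$ coordinates of $\varphi(x)$ lie in $Y$. If $|Y|\le\sqrt k+1$, then $H[V_Y]$ is a forest.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\ell$ with $(1-\eta)^\ell\le1/32$, and an even $t\ge4\ell\log\Delta$. Let $k$ satisfy $(\sqrt k+1)/k\le1/32$, and identify $[k]$ with $\mathbb Z_k$. Let $H_0$ be an Erd\H{o}s--Sachs graph for a large $g$, and orient its edges arbitrarily.

Give each edge $e$ of $H_0$ an independent vector $z_e\in\mathbb Z_k^t$. Each coordinate of $z_e$ is independently \emph{refreshed} with probability $\eta$. A refreshed coordinate is uniformly random, and the other coordinates are $0$. Let $V(H)=V(H_0)\times\mathbb Z_k^t$. For each edge $e=(x,y)$ of $H_0$ and each $w\in\mathbb Z_k^t$, join $(x,w)$ to $(y,w+z_e)$. Put $\varphi(x,w)=w$. The graph $H$ is $\Delta$-regular. By Markov's inequality, the first property holds with probability at least $1/2$.

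A cycle in $H$ projects to a closed non-backtracking walk in $H_0$, so it has length at least $g$. Any $g-1$ consecutive edges of it project to a path in $H_0$. Fix a set $Y$ with $|Y|\le\sqrt k+1$, a path with $g-1$ edges in $H_0$, and a starting vector $w$. We bound the probability that the lift of the path starting from $w$ stays in $V_Y$.

Cut the path into $\lfloor(g-1)/\ell\rfloor$ blocks of $\ell$ edges, and condition on all blocks before a given one. At the end of this block the $t$ coordinates are independent. Each lies in $Y$ with probability at most $(1-\eta)^\ell+|Y|/k\le1/16$. So the vertex at the end of the block lies in $V_Y$ with probability at most $2^t16^{-t/2}=2^{-t}$. The whole lift therefore stays in $V_Y$ with probability at most
\[
2^{-t\lfloor(g-1)/\ell\rfloor}\le2^t\Delta^{-4(g-1)}.
\]
There are at most $2^kk^t\Delta^{2g}$ choices of $Y$, $w$ and the path. Hence the second property fails with probability tending to $0$ as $g\to\infty$.
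\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:regular}}]
For the algorithm, take in each component of the constraint graph a spanning tree and one further edge. The resulting subgraph has treewidth at most $2$ and contains a $2/\Delta$ fraction of the edges. Its constraints can all be satisfied, and dynamic programming finds such an assignment in polynomial time.

For the lower bound we may assume $\eps<1$. Suppose that some algorithm distinguishes the two cases in FPT time with exponent $c_0\ge1$. Let $t$ be given by Lemma~\ref{lem:graph} for $\eta=\eps/8$. Apply Theorem~\ref{thm:main} with $1/2$ in place of $\eps$ and with $c=3tc_0$, to obtain a large $k$. Take $H$ and $\varphi$ from Lemma~\ref{lem:graph}, and put $L=t|V(H)|$. These are fixed objects. Let $G$ be an $n$-vertex graph colored with $k$ colors.

\smallskip\noindent{\bf Construction:}
The constraint graph is $H$. The domain of $x\in V(H)$ consists of the tuples $(v_1,\dots,v_t)$ that form a clique in $G$ and have colors $\varphi(x)$. If some domain is empty, then $G$ has no colorful clique and we reject. The constraint on an edge $xy$ requires the two tuples to agree in every coordinate where $\varphi(x)$ and $\varphi(y)$ agree. The instance has size $O(n^{3t})$, so the supposed algorithm runs in time $O(n^c)$.

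\smallskip\noindent{\bf Completeness.}
A colorful clique of $G$ gives an assignment that satisfies every constraint.

\smallskip\noindent{\bf Soundness.}
Let $G$ be $(\sqrt k,L)$-sparse, and fix an assignment. It uses at most $L$ vertices of $G$. Order them so that each has at most $\sqrt k$ later neighbors. Order the pairs $(v,i)$, where $v$ is one of these vertices and $i\in[t]$, first by $v$ and then by $i$. A vertex $x$ of $H$ with tuple $(v_1,\dots,v_t)$ holds the $t$ pairs $(v_i,i)$. Let $\low(x)$ be the set of the first $t/2$ of them.

Now take a second, uniformly random, order on all pairs. The \emph{leader} of $x$ is the first element of $\low(x)$ in this random order. Let $xy$ be a satisfied edge along which $\varphi$ changes in $j$ coordinates. The pairs held by $y$ arise from those held by $x$ by at most $j$ replacements, and each replacement changes the lower half by at most one replacement. So $x$ and $y$ have different leaders with probability
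\[
\frac{|\low(x)\,\triangle\,\low(y)|}{|\low(x)\cup\low(y)|}\le\frac{4j}{t}.
\]
By the first property in Lemma~\ref{lem:graph}, there is an order in which at most $8\eta|E(H)|$ satisfied edges join vertices with different leaders.

Consider the vertices of $H$ with a given leader $(v,i)$. Let $Y$ be the set of colors of $v$ and of its later neighbors, so $|Y|\le\sqrt k+1$. Each of these vertices of $H$ holds at least $t/2$ pairs that come after $(v,i)$ in the first order. The vertex of $G$ in such a pair is $v$ or a later neighbor of $v$, because the tuple forms a clique. Hence all these vertices of $H$ lie in $V_Y$, and they induce a forest.

So fewer than $|V(H)|$ edges join vertices with the same leader. The number of satisfied edges is at most
\[
|V(H)|+8\eta|E(H)|=(2/\Delta+\eps)|E(H)|.
\]
The supposed algorithm thus contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Parameterized Inapproximability of \textsc{Capacitated Vertex Cover}}\label{sec:cap}

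We use two reductions of Lokshtanov et al.~\cite{LSSSX25}. The first, in their Section~5, is an FPT reduction from \textsc{3-Regular 2-CSP} to \textsc{Capacitated Vertex Cover} in multigraphs. It turns any constant gap with perfect completeness into a constant gap in the solution size. The second, in their Section~6.2, maps an instance of \textsc{Multi-Dimensional Knapsack}, with numbers written in unary, to an instance of \textsc{Weighted Capacitated Vertex Cover} in multigraphs. The minimum weight equals the optimum of the knapsack instance, and the solution size grows by the dimension.

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:cap}}]
The first item follows from Theorem~\ref{thm:regular} and the first reduction.

For the second item, let $G$ be the graph constructed in the proof of Lemma~\ref{lem:base}, and put $k=K$. For $p\ne p'$, the slot $(p,p')$ is used by exactly the vertices of colors $p$ and $p'$. Read slot values as integers below $W=2^m$. We create one vector for each vertex, using the equality gadget of~\cite{LSSSX25}.
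\begin{itemize}
\item Each color has one coordinate, with target $1$. The vertices of that color have entry $1$ there.
\item Each slot $(p,p')$ with $p\ne p'$ has two coordinates, each with target $2W$. A vertex that gives this slot the value $z$ has entries $(W+z,W-z)$ if its color is $p$, and $(W-z,W+z)$ if its color is $p'$.
\end{itemize}
All other entries are $0$.

A colorful clique gives a solution of size $k$. Conversely, every solution uses every color. If two colors are each used exactly once, then their two vertices agree on both shared slots. So the vertices whose color is used exactly once form a consistent set. If $G$ is $h$-bounded, every solution therefore has size at least $2k-h$. For large $b$ we have $h<(\log k)^{2d+3}$, so we may take $a=2d+3$.

The dimension depends only on $k$, and the instance has size $2^{O(m)}=2^{O(N/b)}$ even in unary. An FPT algorithm would thus contradict PEH once $b$ is large. The second reduction transfers this gap to the weighted problem.
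\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that, unless systems of low-degree equations over $\F_2$ can be solved in subexponential time, no FPT algorithm improves the exponent of the trivial approximation for \textsc{Densest $k$-Subgraph}, \textsc{2-CSP} or \textsc{Smallest $k$-Edge Subgraph}. Under the same assumption, the threshold for satisfiable \textsc{$\Delta$-Regular 2-CSP} is exactly $2/\Delta$.

Three questions remain. First, can the ratio $k^{1-\eps}$ be raised to $o(k)$, matching the average-case bound of~\cite{MRS21}? Each round of our amplification raises the size of the instance to a constant power, and this limits the number of rounds. Second, can PEH be replaced by $\mathsf{FPT}\ne\mathsf{W[1]}$? That would in particular derive PIH from $\mathsf{FPT}\ne\mathsf{W[1]}$. Only Lemma~\ref{lem:base} uses the equations, so it is the only step that would need a new proof. Third, what is the optimal FPT-approximation ratio for unweighted \textsc{Capacitated $d$-Hitting Set}?

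\end{document}
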